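\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{remk}[prop]{Remark}
\newtheorem{theo}[prop]{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{On the Martin boundary and the limiting shape of Young diagrams with Macdonald weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The Vershik--Kerov approximation theorem is proved for the Young graph with Macdonald weights, for all $q,t\in(-1,1)$: the Martin kernel converges along a sequence of diagrams if and only if the row and column frequencies converge. For every extreme coherent measure, the law of large numbers is also obtained, and the fluctuations are identified with the spectrum of a block Gaussian matrix. This contains the central limit theorem conjectured by Bufetov and Petrov for random triangular matrices over a finite field.
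\end{abstract}

\section{Introduction}

Let $q,t\in(-1,1)$, let $P_\la=P_\la^{q,t}$ be the Macdonald symmetric functions, and let $p_1,p_2,\dots$ be the power sums. Multiplication by $p_1$ adds a box to a Young diagram,
$$p_1P_\mu=\sum_{\la=\mu+\square}\psi'_{\la/\mu}P_\la ,$$
with positive coefficients recalled in Section 2. A standard tableau $T$ of shape $\la/\mu$ is a way of growing $\la$ from $\mu$ one box at a time, and its weight $W(T)$ is the product of the coefficients met on the way. Let $\dim(\mu,\la)$ be the total weight of these tableaux, and let $\dim\la=\dim(\emptyset,\la)$. The {\it Martin kernel} is
$$\mathcal K(\mu,\la)=\frac{\dim(\mu,\la)}{\dim\la},$$
and the {\it Martin boundary} is the set of its pointwise limits as $|\la|\to\infty$.

Let $\Omega$ be the Thoma simplex, i.e., the compact set of pairs $\omega=(\al,\beta)$ of non-increasing nonnegative sequences with $\gamma:=1-\sum\al_i-\sum\beta_i\ge0$. With $\kappa=(1-t)/(1-q)$, symmetric functions are evaluated at $\omega$ by the rules
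\begin{equation}\label{spec}
p_1=\gamma+\sum_i\al_i+\sum_i\beta_i,\qquad
p_r=\sum_i\al_i^r+(-1)^{r-1}\frac{1-q^r}{1-t^r}\sum_i(\kappa\beta_i)^r,\quad r\ge2 .
\end{equation}
Then $M_n^\omega(\la):=\dim\la\cdot P_\la(\omega)$ is a probability measure on the diagrams of size $n$. We say that diagrams $\la^n$, with $|\la^n|\to\infty$, {\it have frequencies} $\omega$ if $\la^n_i/|\la^n|\to\al_i$ and $(\la^n)'_i/|\la^n|\to\beta_i$ for every $i$, where the prime denotes transposition.

When $q=t$, all the weights equal one, and the $M^\omega_n$ describe the extreme characters of the infinite symmetric group, found by Thoma \cite{Th}. Vershik and Kerov \cite{VK} explained this classification by an approximation theorem: $\mathcal K(\cdot,\la^n)$ converges exactly when $\la^n$ has frequencies, and then
\begin{equation}\label{VK}
\mathcal K(\mu,\la^n)\longrightarrow P_\mu(\omega).
\end{equation}
Kerov, Okounkov and Olshanski \cite{KOO} extended this to Jack weights. In both cases, the kernel is a normalized polynomial in the rows of $\la$, a tool which is missing for Macdonald weights. For these, Kerov \cite{Ke} conjectured that (\ref{spec}) gives all the nonnegative specializations, and Matveev \cite{Mat} proved it. His theorem identifies the extreme harmonic functions, i.e., the minimal boundary. It does not say along which sequences the kernel converges, nor that all its limits are extreme. To the best of our knowledge, (\ref{VK}) has remained open, even for $q=0$, $t\neq0$.

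The companion question is the behavior of a diagram drawn from $M_n^\omega$. When $q=t$ and $\al_1+\cdots+\al_m=1$, this diagram is the RSK shape of an inhomogeneous random word. Its fluctuations are then given by a direct sum of GUEs with a trace constraint (Johansson \cite{Jo}, Its, Tracy and Widom \cite{ITW}, Houdr\'e and Xu \cite{HX}). Central limit theorems for more general $\omega$, still with $q=t$, are due to F\'eray and M\'eliot \cite{FM}, M\'eliot \cite{Me} and Bufetov \cite{Bu}. When $q=0$ and $1/t$ is the order of a finite field, $M_n^\omega$ is the law of the Jordan type of the $n\times n$ corner of an infinite unitriangular matrix, drawn from an ergodic conjugation invariant measure (\cite{GKV}, \cite{BP}). There, Borodin \cite{Bo} proved the law of large numbers and the central limit theorem for the Haar measure. Bufetov and Petrov \cite{BP}, with a randomized RSK algorithm, proved the law of large numbers when $\gamma=0$, and conjectured the central limit theorem for distinct parameters.

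Both questions are settled below, for all $q,t\in(-1,1)$ and all $\omega$. Our starting point is the mechanism used in \cite{HX}. On the scale $\sqrt n$, the most probable letters account for the top rows, so that the diagram splits into homogeneous blocks, tied together only through the letter counts. In \cite{HX} this is read from a last passage representation. We do not have such a representation, and we obtain the splitting from the weights themselves, in which distant boxes interact exponentially weakly. In this form, it also applies to tableaux of an arbitrary prescribed shape, and this leads to (\ref{VK}).

The paper is organized as follows. Section 2 contains the splitting estimates. In Section 3, we prove the law of large numbers (Theorem \ref{LLN}) and identify the fluctuations (Theorem \ref{CLT}). In Section 4, Poissonization is used to show that the rows and columns of a random tableau of any shape grow linearly (Theorem \ref{conc}), and the Martin boundary is then determined (Theorem \ref{Martin}). A lemma on Macdonald polynomials in a fixed number of variables is left to the Appendix.

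\section{Macdonald Weights}

We first recall some formulas from \cite[Chapter VI, Sections 4--7]{Mac}. In this section and in Section 4, the constants $C$, and those implied by $O(\cdot)$, depend only on $q$ and $t$. Let $\vartheta=\max(|q|,|t|,1/2)$, and let
\begin{equation}\label{b}
b(a,l)=\frac{1-q^at^{l+1}}{1-q^{a+1}t^l},\qquad\text{so that}\qquad|\log b(a,l)|\le C\vartheta^{a+l},\quad a,l\ge0 .
\end{equation}
For a box $s\in\la$ with arm $a$ and leg $l$, set $b_\la(s)=b(a,l)$, and set $b_\la(s)=1$ if $s\notin\la$. By (\ref{b}), any product of the $b_\la(s)$ over distinct boxes of one row, or of one column, lies in $[C^{-1},C]$. Let $Q_\la=P_\la\prod_sb_\la(s)$. If $\mathcal R$ and $\mathcal C$ are the unions of the rows and of the columns meeting $\la/\mu$, let
$$\psi_{\la/\mu}=\prod_{s\in\mathcal R\setminus\mathcal C}\frac{b_\mu(s)}{b_\la(s)},\qquad
\varphi'_{\la/\mu}=\prod_{s\in\mathcal R}\frac{b_\mu(s)}{b_\la(s)},\qquad
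\psi'_{\la/\mu}=\prod_{s\in\mathcal C\setminus\mathcal R}\frac{b_\la(s)}{b_\mu(s)} .$$
The first of these is used for horizontal strips and the other two for vertical strips; they are zero otherwise. The Pieri rules are
\begin{equation}\label{Pieri}
Q_{(r)}Q_\mu=\sum_{|\la/\mu|=r}\psi_{\la/\mu}Q_\la,\qquad e_rP_\mu=\sum_{|\la/\mu|=r}\psi'_{\la/\mu}P_\la .
\end{equation}

By a {\it specialization} we mean a triple $\sigma=(\al,\beta,\gamma)$ of nonnegative summable parameters, acting by (\ref{spec}), where $p_1(\sigma)$ need not be $1$. For a union of specializations,
\begin{equation}\label{branch}
P_{\la/\mu}(\sigma_1\cup\sigma_2)=\sum_\nu P_{\nu/\mu}(\sigma_1)P_{\la/\nu}(\sigma_2).
\end{equation}
At a single parameter $\al_i$, or $\beta_i$, the value of $P_{\la/\mu}$ is respectively
\begin{equation}\label{single}
\psi_{\la/\mu}\,\al_i^{|\la/\mu|},\qquad\text{or}\qquad\varphi'_{\la/\mu}\,(\kappa\beta_i)^{|\la/\mu|}.
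\end{equation}
Every specialization is a limit of finite unions of these (truncate $\al$ and $\beta$, and replace $\gamma$ by $N$ further $\al$-parameters equal to $\gamma/N$). In particular, $P_{\la/\mu}(\sigma)\ge0$. Finally, Macdonald duality provides numbers $c_\la>0$ such that, for every standard tableau $T$ of shape $\la$,
\begin{equation}\label{dual}
P^{q,t}_\la(\al,\beta,\gamma)=c_\la P^{t,q}_{\la'}(\beta,\al,\gamma),\qquad W^{q,t}(T)=c_\la^{-1}W^{t,q}(T').
\end{equation}
Hence statements on rows, valid for all $(q,t)$, also hold for columns.

Our first estimate is a comparison with the Schur polynomials $s_\mu$.

\begin{lem}\label{finite}
Let $\mu$ have at most $m$ rows and at most $n$ boxes, $n\ge1$, and let $z_1\ge\cdots\ge z_m\ge0$. Then, with $z^\mu=\prod z_i^{\mu_i}$,
$$C^{-m^2}s_\mu(z)\le P_\mu(z)\le C^{m^2}s_\mu(z),\qquad z^\mu\le P_\mu(z)\le(Cn)^{m^2}z^\mu .$$
\end{lem}

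\noindent{\bf Proof.} By (\ref{branch}) and (\ref{single}), $P_\mu(z)$ is a sum over semi-standard tableaux. Each has $m$ strips, meeting at most $m$ rows each, and so its coefficient lies in $[C^{-m^2},C^{m^2}]$. There are at most $(n+1)^{m^2}$ tableaux. The largest monomial is $z^\mu$, and its coefficient is $1$. \hfill$\Box$

\medskip
Given $m$, write $\ol\la=(\la_1,\dots,\la_m)$ and $\ul\la=(\la_{m+1},\la_{m+2},\dots)$. The next two lemmas separate these two parts.

\begin{lem}\label{split}
Let $\sigma$ be a specialization with largest $\al$-parameter $\al_1$, let $\mu\subset\ol\la$, and let $k=|\ol\la/\mu|$.
\begin{itemize}
\item[(i)] If $\theta>\al_1$ and $A=\exp\big(Cp_1(\sigma)/(\theta-\al_1)\big)$, then $P_{\la/\mu}(\sigma)\le A^m\theta^kP_{\ul\la}(\sigma)$.
\item[(ii)] If $\mu_m\ge\la_{m+1}+G$, with $G\ge0$, then
$P_{\la/\mu}(\sigma)=P_{\ol\la/\mu}(\sigma)P_{\ul\la}(\sigma)\,e^{O(k\vartheta^G)}$.
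\end{itemize}
\end{lem}

\noindent{\bf Proof.} By passing to the limit, we may assume that $\sigma$ is a finite union of single parameters. Then $P_{\la/\mu}(\sigma)$ is a sum over chains of strips, weighted by (\ref{single}). Both $\psi$ and $\varphi'$ have one factor, lying in $[C^{-1},C]$, for each row met by the strip. Arms and legs do not depend on the rows above, and a horizontal strip has no box above another box of its outer diagram. So the factors of the rows of index larger than $m$ are exactly those of the induced chain from $\emptyset$ to $\ul\la$.

A chain is determined by this induced chain, together with the number of boxes which each strip has in each of the first $m$ rows. Therefore $P_{\la/\mu}(\sigma)$ is at most $P_{\ul\la}(\sigma)$ times the product, over $i\le m$, of the coefficients of $z^{\la_i-\mu_i}$ in
$$\prod_j\Big(1+\frac{C\al_jz}{1-\al_jz}\Big)\prod_j(1+C\kappa\beta_jz).$$
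Evaluating this series at $z=1/\theta$ gives (i).

In (ii), the two parts of $\la/\mu$ share no row and no column, so the chains correspond bijectively to the pairs of chains for $\ol\la/\mu$ and for $\ul\la$. In a factor attached to one of the first $m$ rows, erasing $\ul\la$ only affects boxes in the first $\la_{m+1}$ columns. These have distinct arms, all at least $G$, so the factor changes by $e^{O(\vartheta^G)}$. There are at most $k$ such factors. \hfill$\Box$

\medskip
For standard tableaux, the formula for $\psi'$ shows that $W(T)$ has one factor for each pair of boxes $(i,c)$, $(j,c)$, $i<j$, of the same column, the lower one being added by $T$. If $a$ is the arm of $(i,c)$ at the time when $(j,c)$ is added, this factor is
\begin{equation}\label{pair}
\frac{b(a,j-i)}{b(a,j-i-1)}=\exp\big(O(\vartheta^{a+j-i})\big).
\end{equation}
In particular, the weight of one step lies in $[C^{-1},C]$. It is $e^{O(\vartheta^G)}$ if the row which grows is shorter by at least $G$ than the preceding one, and it is $1$ for the first row.

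\begin{lem}\label{standard}
Let $|\la|=n$ and $m\ge1$.
\begin{itemize}
\item[(i)] $\displaystyle\dim\la\le\frac{n!}{\la_1!\cdots\la_m!\,|\ul\la|!}\,\dim\ul\la$.
\item[(ii)] If $T$ has shape $\la$, and $\ol T$, $\ul T$ are the standard tableaux which it induces on $\ol\la$, $\ul\la$, then $W(T)=W(\ol T)W(\ul T)\,e^{O(\la_{m+1})}$.
\item[(iii)] $\dim(\la+\square)\le C(n+1)\dim\la$.
\end{itemize}
\end{lem}

\noindent{\bf Proof.} (i) Take the specialization with $\al=\beta=0$ and $\gamma=1/\kappa$. By the Cauchy identity, $\sum_\nu Q_\nu(\sigma)P_\nu=e^{p_1}$, so $Q_\nu(\sigma)=\dim\nu/|\nu|!$. For $\nu=(\la_2,\la_3,\dots)$, the strip $\la/\nu$ meets every column of $\la$, and so $\psi_{\la/\nu}=1$. Then (\ref{Pieri}) gives $Q_\la(\sigma)\le Q_\nu(\sigma)/\la_1!$, and it remains to iterate.

(ii) The quotient is the product of the factors (\ref{pair}) with $i\le m<j$. Only $\la_{m+1}$ columns contribute, and $\sum_{i\le m<j}\vartheta^{j-i}\le C$.

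(iii) Erasing the added box $(i,c)$ from a tableau is an at most $(n+1)$-to-one map. It removes the factors whose lower box is $(i,c)$. The only other factors to change are those of pairs $(i,c')$, $(j,c')$, $c'<c$, whose lower box came after $(i,c)$; their arm goes from $c-c'$ to $c-c'-1$. By (\ref{pair}), $\log W$ changes by $O(1)$. \hfill$\Box$

\section{Random Young Diagrams and Thoma Parameters}

In this section, $\omega\in\Omega$ is fixed and $\la^n$ has law $M_n^\omega$, the $\la^n$ being coupled in an arbitrary way. Constants may now also depend on $\omega$ and on the other fixed parameters.

\begin{theo}\label{LLN}
Almost surely, $\la^n$ has frequencies $\omega$.
\end{theo}

\noindent{\bf Proof.} Fix $m$ and $\theta>\al_{m+1}$, and let $\sigma$ be $\omega$ with $\al_1,\dots,\al_m$ removed. By (\ref{branch}), Lemma \ref{finite} and Lemma \ref{split}(i),
$$P_\la(\omega)=\sum_{\mu\subset\ol\la}P_\mu(\al_1,\dots,\al_m)P_{\la/\mu}(\sigma)\le n^{O(1)}P_{\ul\la}(\sigma)\prod_{i=1}^m\max(\al_i,\theta)^{\la_i}.$$
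Multiply by the bound of Lemma \ref{standard}(i), and sum over $\ul\la$. With $r=n-|\nu|$, and since $\sum_{|\eta|=r}\dim\eta\,P_\eta=p_1^r$, this gives
\begin{equation}\label{multi}
M_n^\omega(\ol\la=\nu)\le n^{O(1)}\frac{n!}{\nu_1!\cdots\nu_m!\,r!}\Big(1-\sum_{i=1}^m\al_i\Big)^r\prod_{i=1}^m\max(\al_i,\theta)^{\nu_i}.
\end{equation}
Let $\varepsilon>0$. If $\al_i>0$, choose $m\ge i$ with $\al_m>\al_{m+1}$, and $\theta=\al_m$. The right side of (\ref{multi}) is then $n^{O(1)}$ times a multinomial probability, so $M_n^\omega(|\la_i-n\al_i|>\varepsilon n)$ decays exponentially. If $\al_i=0$, choose $m=i$ and $\theta<1$. Then $M_n^\omega(\la_i>\varepsilon n)\le n^{O(1)}\theta^{\varepsilon n}(m+1)^n$, which decays exponentially for $\theta$ small. The Borel--Cantelli lemma settles the rows, and (\ref{dual}) the columns. \hfill$\Box$

\medskip
To describe the fluctuations, let $m,m'\ge0$ be such that $\al_m>\al_{m+1}$ if $m>0$, and $\beta_{m'}>\beta_{m'+1}$ if $m'>0$. Set $N=m+m'$ and
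$$(v_1,\dots,v_N)=(\al_1,\dots,\al_m,\beta_1,\dots,\beta_{m'}).$$
A {\it block} is a maximal set of indices carrying equal $\al$'s, or a maximal set carrying equal $\beta$'s. Let ${\bf X}$ be the direct sum of independent GUE matrices, one for each block, with standard normal diagonal entries. Let ${\bf D}=\diag(\sqrt{v_1},\dots,\sqrt{v_N})$, and let
$${\bf X}^0={\bf X}-\frac{\tr({\bf DX})}{1+\sqrt{1-\sum v_i}}\,{\bf D}.$$
The law of ${\bf X}^0$ is invariant under conjugation by block diagonal unitary matrices, and its diagonal has covariance $(\delta_{ij}-\sqrt{v_iv_j})$. When $m'=0$ and $\sum v_i=1$, this is the generalized traceless GUE of \cite{HX}.

\begin{theo}\label{CLT}
As $n\to\infty$, and writing $\la$ for $\la^n$, the vector
$$\xi^n=\left(\frac{\la_1-n\al_1}{\sqrt{n\al_1}},\dots,\frac{\la_m-n\al_m}{\sqrt{n\al_m}},\frac{\la'_1-n\beta_1}{\sqrt{n\beta_1}},\dots,\frac{\la'_{m'}-n\beta_{m'}}{\sqrt{n\beta_{m'}}}\right)$$
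converges in law to the spectrum of ${\bf X}^0$, listed in non-increasing order within each block.
\end{theo}

\noindent{\bf Proof.} For $x,y\in\R^d$, and with $dU$ the Haar probability measure, let
\begin{equation}\label{orbit}
I(x;y)=\int_{U(d)}\exp\tr\big(\diag(y)\,U\diag(x)\,U^*\big)\,dU .
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{Lip}
|\log I(x;y)-\log I(\tilde x;y)|\le|y|\,|x-\tilde x|.
\end{equation}
For $x,y\in\R^N$, let $\mathcal I(x;y)$ be the product of the integrals (\ref{orbit}) over the blocks.

Fix $y\in\R^N$, and set $z_i=\exp(y_i/\sqrt{nv_i})$. Let $\omega_z$ be the specialization obtained from $\omega$ by replacing each $v_i$ by $v_iz_i$, the other parameters, $\gamma$ included, being unchanged. By (\ref{branch}), $P_\la(\omega_z)$ is a polynomial in $z$ with nonnegative coefficients. Let
$$R_n(y)=\frac{P_{\la^n}(\omega_z)}{P_{\la^n}(\omega)}\exp\Big(-\sum_iy_i\sqrt{nv_i}\Big).$$
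Since $\sum_{|\la|=n}\dim\la\,P_\la(\omega_z)=\big(1+\sum v_i(z_i-1)\big)^n$,
\begin{equation}\label{Laplace}
\E R_n(y)\longrightarrow\exp\Big(\frac12\sum_iy_i^2-\frac12\Big(\sum_iy_i\sqrt{v_i}\Big)^2\Big)=\E\,e^{\tr(\diag(y){\bf X}^0)}.
\end{equation}
Moreover, $R_n(y)^2\le R_n(2y)$ by Jensen's inequality, so the $R_n(y)$ are uniformly integrable.

We claim that there is $c>0$ such that, for every deterministic sequence $\la^n$ with $|\la^n|=n$, frequencies $\omega$, and $P_{\la^n}(\omega)>0$,
\begin{equation}\label{claim}
\liminf_{n\to\infty}\frac{R_n(y)}{\mathcal I(\xi^n;y)}\ge c,
\end{equation}
and that this ratio tends to $1$ along any subsequence on which $\xi^n$ is bounded.

To prove the claim, we remove the blocks one at a time. Suppose that the first one is $\al_1=\cdots=\al_d=a>\al_{d+1}$. Cut $\la=\la^n$ below row $d$, let $\sigma$ and $\sigma_z$ be $\omega$ and $\omega_z$ without this block, and let $\ol z=(z_1,\dots,z_d)$. Then
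\begin{equation}\label{peel}
P_\la(\omega_z)=\sum_{\mu\subset\ol\la}P_\mu(a\ol z)P_{\la/\mu}(\sigma_z).
\end{equation}
By Lemma \ref{split}(ii), the term $\mu=\ol\la$ equals $P_{\ol\la}(a\ol z)P_{\ul\la}(\sigma_z)$. Fix $\theta\in(\al_{d+1},a)$. By Lemma \ref{finite} and Lemma \ref{split}(i), a term with $|\ol\la/\mu|=k$ is at most $n^{O(1)}(\theta/(a\min_iz_i))^k$ times this one. So the terms with $k>\log^2n$ form a vanishing fraction of (\ref{peel}).

For the other terms, $\mu_d-\la_{d+1}$ is of order $n$, and Lemma \ref{split}(ii) applies. Also $P_{\ol\la/\mu}(\sigma_z)=(1+o(1))P_{\ol\la/\mu}(\sigma)$, since the left side is a polynomial in $z$, of degree at most $\log^2n$, with nonnegative coefficients. All of this holds as well for $y=0$, and therefore
\begin{equation}\label{peel2}
\frac{P_\la(\omega_z)}{P_\la(\omega)}=(1+o(1))\,\frac{P_{\ul\la}(\sigma_z)}{P_{\ul\la}(\sigma)}\sum_{|\ol\la/\mu|\le\log^2n}w_\mu\frac{P_\mu(\ol z)}{P_\mu(1^d)},
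\end{equation}
where the probability weights $w_\mu$ are proportional to $P_\mu(a,\dots,a)P_{\ol\la/\mu}(\sigma)$. By Lemma \ref{GT} of the Appendix and by (\ref{Lip}), the last sum is within constant factors of
$$I(\ol\la;\log\ol z)=e^{\sqrt{na}\,(y_1+\cdots+y_d)}\,I(\xi^n_1,\dots,\xi^n_d;y_1,\dots,y_d),$$
and is equivalent to it when $\xi^n$ is bounded.

Only a gap of order $n$ below the block, and the strict inequality between the parameters, were used to obtain (\ref{peel2}). The argument can thus be repeated on $P_{\ul\la}(\sigma_z)/P_{\ul\la}(\sigma)$, until $m$ rows have been removed. We then transpose, using (\ref{dual}), and treat the blocks of $\beta$ in the same way. The corresponding columns have been shortened by $m$, which is immaterial by (\ref{Lip}). The ratio left at the end does not involve $z$ and equals $1$. The claim is proved.

By Theorem \ref{LLN}, the claim applies to almost every realization. Now $\sum_{i,\pm}\mathcal I(x;\pm{\bf e}_i)\to\infty$ as $|x|\to\infty$, where $({\bf e}_i)$ is the canonical basis. So (\ref{Laplace}), (\ref{claim}) and Markov's inequality show that $(\xi^n)$ is tight. It follows that $R_n(y)-\mathcal I(\xi^n;y)\to0$ in probability. If $\xi$ is a limit in law of a subsequence of $(\xi^n)$, uniform integrability gives
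$$\E\,\mathcal I(\xi;y)=\E\,e^{\tr(\diag(y){\bf X}^0)},\qquad y\in\R^N .$$
Let ${\bf H}=U\diag(\xi)U^*$, with $U$ an independent Haar distributed block diagonal unitary matrix. We have shown that $\E e^{\tr({\bf AH})}=\E e^{\tr({\bf AX}^0)}$ for diagonal ${\bf A}$. By invariance, the same is true for every block diagonal Hermitian ${\bf A}$. Hence ${\bf H}$ and ${\bf X}^0$ have the same law, and so do their spectra. \hfill$\Box$

\begin{remk}
\begin{itemize}
\item[(i)] When the blocks are singletons, the variables $(\la_i-n\al_i)/\sqrt n$ and $(\la'_j-n\beta_j)/\sqrt n$ are asymptotically jointly Gaussian, with covariance $(v_i\delta_{ij}-v_iv_j)$. For $q=0$ this is the conjecture of \cite{BP}, where the column parameters are our $(1-t)\beta_j$. The further choice $\al_i=(1-t)t^{i-1}$ is the case treated in \cite{Bo}.
\item[(ii)] The limit does not depend on $q$ and $t$. In particular, Jordan blocks with equal frequencies repel each other as GUE eigenvalues do, over every finite field.
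\item[(iii)] Recognizing the GUE from normalized characters and unitary invariance is a known device in the Schur case; see Gorin and Panova \cite{GP}, and Kuperberg \cite{Ku} for a related approach to random words. The removal of a long first row also plays a part in Matveev's proof \cite{Mat}.
\end{itemize}
\end{remk}

\section{Poissonized Tableaux and the Martin Boundary}

Theorem \ref{LLN} concerns typical diagrams, while (\ref{VK}) concerns all of them. So let $\la$ be any diagram of size $n$, and let $T$ be a standard tableau of shape $\la$ chosen with probability $W(T)/\dim\la$. If $T(k)$ is the diagram formed by its first $k$ boxes, then
\begin{equation}\label{lawT}
\mathbb P(T(k)=\mu)=\dim\mu\cdot\mathcal K(\mu,\la),\qquad|\mu|=k .
\end{equation}

\begin{prop}\label{onescale}
With probability at least $1-C\exp(-n^{7/8})$,
$$\Big|T(k)_i-\frac kn\la_i\Big|\le Cn^{15/16},\qquad\text{for all } i\ge1\text{ and } 0\le k\le n .$$
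\end{prop}

\noindent{\bf Proof.} We may assume that $n$ is large. Let $m=\lceil n^{1/8}\rceil$ and $G=\lceil n^{3/5}\rceil$, and cut $\la$ below row $m$. Note that $\la_{m+1}\le n/m$, and that $n/m$, $m^3\log n$ and $m^2G\log n$ are all $O(n^{7/8})$.

A {\it Poissonized tableau} on an interval $J$ (see, e.g., \cite{GR}) assigns to each box a time in $J$, increasingly along rows and columns. We give these tableaux the Lebesgue measure, multiplied by the weight $W$ of the standard tableau recording the order of the times. For the shape $\nu/\mu$, with $k$ boxes, the total mass is $|J|^k\dim(\mu,\nu)/k!$. Take the shape $\la$ and $J=[0,m]$, so that the mass is
$$Z=\frac{m^n\dim\la}{n!}.$$
After normalization, the order of the times has the law of $T$, and the set of times is an independent uniform sample of size $n$. Let $x_i(s)$ be the length of row $i$ at time $s$.

The lower part of the tableau acts as a barrier for the first $m$ rows. We attach to it some reference paths, and compare with $Z$ the mass of the tableaux which stray from them.

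\medskip
\noindent{\it Reference paths.} Fix a Poissonized tableau $S$ of shape $\ul\la$ on $[0,m]$, and let $y_j$ be the length of its first row at time $j=0,\dots,m$. Let $c_1\ge\cdots\ge c_m\ge0$ be the increments of the least concave majorant of $(y_j)$. Their sum is $\la_{m+1}$. For $i\le m$, let $a_i\ge0$ be the largest number such that $\sum_j\max(c_j,a_i)=\la_i$, and set
$$d_{ij}=\max(c_j,a_i),\qquad f_i(j)=\sum_{l\le j}d_{il},\qquad\Psi(S)=\sum_{i,j\le m}\big(d_{ij}-d_{ij}\log(d_{ij}+1)\big).$$
Then $d_{ij}$ is non-increasing in each index, $f_i(j)\ge y_j$, and $f_i(m)=\la_i$. By concavity, and since $ma_i\le\la_i$,
\begin{equation}\label{nearlinear}
0\le f_i(j)-j\la_i/m\le\la_{m+1}.
\end{equation}
If $d_{ij}>d_{i,j+1}$, then $c_j>a_i$ and $c_j>c_{j+1}$. A least concave majorant touches the sequence wherever its slope changes, so
\begin{equation}\label{touch}
d_{ij}>d_{i,j+1}\quad\Longrightarrow\quad f_i(j)=y_j .
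\end{equation}
Let $Z_*=\int e^{\Psi(S)}W(S)\,dS$.

\medskip
\noindent{\it An upper bound.} Let $\mu\subset\nu\subset\ol\la$, let $k=|\nu/\mu|$, and let $z_1\ge\cdots\ge z_m>0$. Since $\dim(\mu,\nu)P_\nu(z)\le p_1(z)^kP_\mu(z)$, Lemma \ref{finite} gives
\begin{equation}\label{step}
\frac{\dim(\mu,\nu)}{k!}\le(Cn)^{m^2}\exp\sum_{i\le m}\big(z_i-(\nu_i-\mu_i)\log z_i\big).
\end{equation}
Fix $S$, and fix values $x_i(j)$, $i,j\le m$, compatible with it, so that $x_i(j)\ge y_j$ and $x_i(m)=\la_i$. Let $\Delta_{ij}=x_i(j)-x_i(j-1)$. Summing by parts and using (\ref{touch}),
\begin{equation}\label{Abel}
\sum_{j\le m}(\Delta_{ij}-d_{ij})\log(d_{ij}+1)=\sum_{j<m}\big(x_i(j)-f_i(j)\big)\log\frac{d_{ij}+1}{d_{i,j+1}+1}\ge0 .
\end{equation}
Let $B$ be a set of indices $(i,j)$ of the form $\{i\le r,\ j\le j_0\}$ or $\{i\le r,\ j>j_0\}$. For $0<h\le2n$, let $\mathcal E_B$ be the event that $\sum_B(\Delta_{ij}-d_{ij})\ge h$. On the time interval $[j-1,j]$, apply (\ref{step}) with
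$$z_i=(d_{ij}+1)\exp\big(\theta\,\mathbf 1_B(i,j)\big),\qquad\theta=\frac h{2n}.$$
These numbers are indeed non-increasing in $i$. By (\ref{Abel}), on $\mathcal E_B$ the exponents add up to at most
$$\Psi(S)+3m^2+(e^\theta-1-\theta)\sum_Bd_{ij}-\theta h\le\Psi(S)+3m^2-\frac{h^2}{4n},$$
where we used $e^\theta-1-\theta\le\theta^2$ and $\sum d_{ij}\le n$. Now sum over the at most $(n+1)^{m^2}$ arrays $(x_i(j))$, use Lemma \ref{standard}(ii), and integrate over $S$. The mass of $\mathcal E_B$ is thus at most
\begin{equation}\label{upper}
Z_*\exp\Big(O(n^{7/8})-\frac{h^2}{4n}\Big).
\end{equation}

\noindent{\it A lower bound.} We next show that
\begin{equation}\label{lower}
Z\ge Z_*\exp\big(-O(n^{7/8})\big).
\end{equation}
Let $\delta$ be the diagram with rows $\delta_i=(m-i)G$, $i\le m$, so that $|\delta|\le m^2G$. From each $S$, we build Poissonized tableaux of shape $\la+\delta$ on $[-1,m+1]$.

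First, the boxes of $\delta$ are filled during $[-1,0]$. This has mass $\dim\delta/|\delta|!\ge C^{-|\delta|}/|\delta|!\ge\exp(-O(n^{7/8}))$.

Second, during $[j-1,j]$, $1\le j\le m$, row $i\le m$ receives $\Delta^*_{ij}=\lceil f_i(j)\rceil-\lceil f_i(j-1)\rceil$ boxes. If the column constraints are ignored, the possible times have volume
$$\prod_{i,j}\frac1{\Delta^*_{ij}!}\ge\exp\big(\Psi(S)-O(m^2\log n)\big),$$
by Stirling's formula and since $|\Delta^*_{ij}-d_{ij}|<1$. At integer times, consecutive rows among the first $m$ differ by at least $G$. By the Dvoretzky--Kiefer--Wolfowitz inequality, all these rows stay within $G/4$ of their linear interpolations, except on a fraction at most $2m^2e^{-G^2/(8n)}\le1/2$ of the volume. On the remaining part, they are always at least $G/2$ apart. There, the column constraints hold, and the product of the weights of these steps is $e^{O(n\vartheta^{G/2})}=e^{O(1)}$.

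Third, the rows below the $m$th follow $S$ with a delay of one unit of time. During $[j,j+1]$, $0\le j\le m$, row $m+1$ then has length at most $y_j\le f_m(j)$, so it never overtakes row $m$.

By Lemma \ref{standard}(ii), the tableaux so obtained have total mass at least $Z_*\exp(-O(n^{7/8}))$. On the other hand, by Lemma \ref{standard}(iii), their mass is at most
$$(m+2)^{n+|\delta|}\,\frac{\dim(\la+\delta)}{(n+|\delta|)!}\le\big(C(m+2)\big)^{|\delta|}\Big(1+\frac2m\Big)^nZ\le Z\exp\big(O(n^{7/8})\big).$$
This proves (\ref{lower}).

\medskip
\noindent{\it Conclusion.} Take for $h$ a large constant multiple of $n^{15/16}$. By (\ref{upper}) and (\ref{lower}), with probability at least $1-\exp(-n^{7/8})$, none of the $O(m^2)$ events $\mathcal E_B$ occurs. Then $|\sum_{i\le r}(x_i(j)-f_i(j))|\le h$ for all $r,j\le m$, and so $|x_i(j)-f_i(j)|\le2h$. By (\ref{nearlinear}) and the monotonicity of $x_i$,
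$$|x_i(s)-s\la_i/m|\le2h+2n/m,\qquad0\le s\le m .$$
For $i>m$ this bound is trivial. Finally, by the Dvoretzky--Kiefer--Wolfowitz inequality again, with probability at least $1-2\exp(-2n^{7/8})$ the time $s_k$ of the $k$th box satisfies $|s_k/m-k/n|\le n^{-1/16}$ for all $k$. Since $T(k)_i=x_i(s_k)$, the result follows. \hfill$\Box$

\medskip
The error in Proposition \ref{onescale} is summable over dyadic scales. This gives an estimate which no longer depends on $n$.

\begin{theo}\label{conc}
For every diagram $\la$ of size $n$, and every $1\le k\le n$, with probability at least $1-C\exp(-k^{7/8})$,
$$\sup_i\left(\Big|\frac{T(k)_i}k-\frac{\la_i}n\Big|+\Big|\frac{T(k)'_i}k-\frac{\la'_i}n\Big|\right)\le Ck^{-1/16}.$$
\end{theo}

\noindent{\bf Proof.} Let $k_j=\min(2^jk,n)$, $j\ge0$, stopping when $n$ is reached. Given $T(k_j)$, the first $k_j$ steps of $T$ form a weighted random tableau of that shape. By Proposition \ref{onescale}, for $j\ge1$ and outside an event of probability $C\exp(-k_j^{7/8})$,
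$$\sup_i\Big|\frac{T(k_{j-1})_i}{k_{j-1}}-\frac{T(k_j)_i}{k_j}\Big|\le2Ck_j^{-1/16}.$$
Since $k_j\ge2^{j-1}k$, summing over $j$ gives the bound for the rows. The bound for the columns follows from (\ref{dual}). \hfill$\Box$

\medskip
We can now determine the Martin boundary. Call $f$ {\it harmonic} if $f(\mu)=\sum_{\la=\mu+\square}\psi'_{\la/\mu}f(\la)$ for all $\mu$, and let $\mathcal H$ be the compact convex set of nonnegative harmonic functions with $f(\emptyset)=1$. We use Matveev's theorem \cite{Mat}: {\it for $q,t\in(-1,1)$, a real homomorphism of the algebra of symmetric functions which sends $p_1$ to $1$, and is nonnegative on every $P_\la$, is the evaluation at some $\omega\in\Omega$.} It implies that every $f\in\mathcal H$ can be written as
\begin{equation}\label{mixture}
f(\mu)=\int_\Omega P_\mu(\omega)\,\pi(d\omega),
\end{equation}
for some probability measure $\pi$.

This implication is the usual ring argument of Vershik and Kerov, which runs as follows. Let $f$ be extreme, and let $F$ be the linear form with $F(P_\mu)=f(\mu)$. The function $\mu\mapsto F(e_rP_\mu)$ is harmonic and, by (\ref{Pieri}), nonnegative. It is at most $C^rf$, because $\psi'_{\la/\mu}\le C^r\dim(\mu,\la)$ for vertical strips with $r$ boxes. Hence it is proportional to $f$, and so $F$ is multiplicative. Since $\omega\mapsto P_\mu(\omega)$ is continuous on $\Omega$, the Krein--Milman theorem gives (\ref{mixture}).

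\begin{theo}\label{Martin}
Let $q,t\in(-1,1)$, and let $\la^n$ be diagrams with $|\la^n|\to\infty$. Then $\mathcal K(\mu,\la^n)$ converges for every $\mu$ if and only if $\la^n$ has frequencies $\omega$, for some $\omega\in\Omega$. In that case,
$$\lim_{n\to\infty}\frac{\dim(\mu,\la^n)}{\dim\la^n}=P_\mu(\omega).$$
The Martin boundary is thus the Thoma simplex, and it coincides with the minimal boundary.
\end{theo}

\noindent{\bf Proof.} Assume that $\la^n$ has frequencies $\omega=(\al,\beta)$. By (\ref{lawT}), $\mathcal K(\mu,\la^n)\le1/\dim\mu$, so it suffices to identify any subsequential limit $f$ of $\mathcal K(\cdot,\la^n)$. Such an $f$ belongs to $\mathcal H$. Let $\pi$ be as in (\ref{mixture}), and let $\mu^k$ be a random diagram of size $k$ with law $\dim\mu\cdot f(\mu)$.

Letting $n\to\infty$ in (\ref{lawT}) and in Theorem \ref{conc}, we find, for each $i$,
$$\mathbb P\left(\big|\mu_i^k/k-\al_i\big|+\big|(\mu^k)'_i/k-\beta_i\big|>Ck^{-1/16}\right)\le C\exp(-k^{7/8}).$$
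But the law of $\mu^k$ is also $\int M_k^{\tilde\omega}\,\pi(d\tilde\omega)$. So, by Theorem \ref{LLN}, the pair $(\mu_i^k/k,(\mu^k)'_i/k)$ converges in law to $(\tilde\al_i,\tilde\beta_i)$, where $\tilde\omega$ has law $\pi$. Therefore $\pi$ is the point mass at $\omega$, and $f(\mu)=P_\mu(\omega)$.

Conversely, assume that the kernels converge. Every subsequence of $(\la^n)$ has a further subsequence with frequencies in $\Omega$. By the first part, all the points $\omega$ so obtained give the same measures $M_k^\omega$. By Theorem \ref{LLN} they are equal, and so $\la^n$ has frequencies.

Finally, Theorem \ref{LLN} shows that every $\omega$ occurs. It also shows that, for $f(\mu)=P_\mu(\omega)$, the only possible $\pi$ in (\ref{mixture}) is the point mass at $\omega$. Hence all the limits are extreme. \hfill$\Box$

\medskip
The theorem of Vershik and Kerov is often stated in terms of characters, and ours has a similar form. Let $\chi^\nu_\rho$ be the irreducible characters of the symmetric group, let $K_{\nu\la}(q,t)$ be the Kostka--Macdonald coefficients, and let $X^\la_\rho=\sum_\nu\chi^\nu_\rho K_{\nu\la}(q,t)$ be the $(q,t)$-Green polynomials \cite[VI.8]{Mac}.

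\begin{cor}
Let $\la^n$, of size $n$, have frequencies $(\al,\beta)$, and let $\rho=(r_1,\dots,r_l)$ have all its parts at least $2$. Then
$$\lim_{n\to\infty}\frac{X^{\la^n}_{\rho\cup1^{n-|\rho|}}}{X^{\la^n}_{1^n}}=\prod_{j=1}^l\left(\frac{(1-q)^{r_j}}{1-q^{r_j}}\sum_i\al_i^{r_j}+(-1)^{r_j-1}\frac{(1-t)^{r_j}}{1-t^{r_j}}\sum_i\beta_i^{r_j}\right).$$
\end{cor}

\noindent{\bf Proof.} For the Macdonald scalar product, and $|\la|=n$,
$$\mathcal K(\mu,\la)=\frac{\langle P_\mu p_1^{n-|\mu|},Q_\la\rangle}{\langle p_1^n,Q_\la\rangle}.$$
By linearity, the limit in Theorem \ref{Martin} remains valid with $p_\rho$ in place of $P_\mu$. Moreover, for $|\eta|=n$, $\langle p_\eta,Q_\la\rangle$ equals $X^\la_\eta\prod_i(1-q^{\eta_i})$, up to a nonzero factor depending only on $\la$ \cite[VI.8]{Mac}. It remains to use (\ref{spec}). \hfill$\Box$

\begin{remk}
\begin{itemize}
\item[(i)] For $q,t\in[0,1)$, the limit above is the Thoma character whose two families of parameters are $\{(1-q)q^j\al_i\}$ and $\{(1-t)t^j\beta_i\}$, $i\ge1$, $j\ge0$.
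\item[(ii)] Let $q=0$, let $g$ be a unipotent matrix of Jordan type $\la$ over a field with $1/t$ elements, and choose uniformly a complete flag stable under $g$. By the relation between Hall polynomials and Hall--Littlewood functions \cite[III.3]{Mac}, the types of the restrictions of $g$ to the subspaces of the flag have the law of $(T(k))_{k\le n}$. Theorem \ref{Martin} therefore says exactly when these types converge in law as the size of $g$ grows.
\item[(iii)] Bufetov and Gorin \cite{BG} derived Thoma's theorem by combining a law of large numbers with a monotonicity property of the laws (\ref{lawT}), for $q=t$. The proof of Theorem \ref{Martin} has a similar outline, with Theorem \ref{conc} in place of monotonicity. We rely on Matveev's classification and do not reprove it, but it is not needed for Theorems \ref{LLN}, \ref{CLT} and \ref{conc}. We have not tried to optimize the exponent $1/16$.
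\end{itemize}
\end{remk}

\section{Appendix}

We prove here the estimate on a single block which was used in Section 3. It has to hold even when some rows of the block are close to each other. Below, $I$ is as in (\ref{orbit}), and $e^u=(e^{u_1},\dots,e^{u_d})$.

\begin{lem}\label{GT}
Fix $d$. Let $\mu=\mu^n$ be diagrams with at most $d$ rows, and let $u=u^n\to0$ in $\R^d$. For $n$ large, the ratio
$$\frac{P_\mu(e^u)}{P_\mu(1^d)\,I(\mu;u)}$$
lies between two positive constants depending only on $d,q,t$. It tends to $1$ if $|u|(\mu_1-\mu_d)$ is bounded.
\end{lem}

\noindent{\bf Proof.} The formulas of Weyl and of Harish-Chandra, together with (\ref{Lip}), give
\begin{equation}\label{HC}
\frac{s_\mu(e^u)}{s_\mu(1^d)}=I\big((\mu_i+d-i)_{i\le d};u\big)\prod_{i<j}\frac{u_i-u_j}{e^{u_i}-e^{u_j}}=(1+o(1))\,I(\mu;u),
\end{equation}
uniformly in $\mu$. The first assertion now follows from Lemma \ref{finite}.

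For the second, we may pass to a subsequence along which each gap $\mu_i-\mu_{i+1}$, $i<d$, has a limit in $\N\cup\{\infty\}$. It is then enough to show that $P_\mu(e^u)/s_\mu(e^u)$ has a limit depending only on these limiting gaps. Indeed, this limit is positive by Lemma \ref{finite}, and is the same for $u=0$.

We argue by induction on $d$, the case $d=1$ being trivial. Removing a column of length $d$ divides $P_\mu$ and $s_\mu$ by the same monomial, so let $\mu_d=0$. With $\tilde u=(u_1,\dots,u_{d-1})$, the branching rule gives
\begin{equation}\label{induct}
\frac{P_\mu(e^u)}{s_\mu(e^u)}=\E\left(\psi_{\mu/\nu}\,\frac{P_\nu(e^{\tilde u})}{s_\nu(e^{\tilde u})}\right).
\end{equation}
Here $\nu$ is random, with $\mu_{i+1}\le\nu_i\le\mu_i$ for $i<d$, and its law is proportional to
$$s_\nu(e^{\tilde u})e^{u_d|\mu/\nu|}=w(\nu)\prod_{i<j<d}(\nu_i-\nu_j+j-i).$$
By (\ref{HC}) and (\ref{Lip}), and since $|u|\mu_1$ is bounded, the function $w$ so defined is bounded above and below. Moreover, it changes by a factor $1+o(1)$, uniformly, when $\nu$ moves by a bounded amount.

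Call $i$ {\it free} if $\mu_i-\mu_{i+1}\to\infty$. As a function of a free coordinate $\nu_i$, the last product is a polynomial of degree less than $d$, positive on $[\mu_{i+1},\mu_i]$. Its maximum there is at most a constant times its average. So each value of $\nu_i$ has probability $O(1/(\mu_i-\mu_{i+1}))$, and both $\mu_i-\nu_i$ and $\nu_i-\mu_{i+1}$ tend to infinity in probability. Consequently $\nu_i-\nu_j\to\infty$ in probability, for $i<j$, unless none of $i,\dots,j$ is free.

Consider now the offsets $\nu_i-\mu_{i+1}$ of the indices which are not free. They range over a fixed finite set. Changing them multiplies $w$, and each of the diverging factors, by $1+o(1)$. Their joint law therefore converges to the law proportional to the product of the remaining factors, and this law depends only on the limiting gaps of $\mu$.

The offsets determine the limiting gaps of $\nu$, and hence, by the induction hypothesis, the limit of $P_\nu(e^{\tilde u})/s_\nu(e^{\tilde u})$. They also determine the limit of $\psi_{\mu/\nu}$, since by \cite[VI.6, Example 2]{Mac},
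$$\psi_{\mu/\nu}=\prod_{1\le i\le j<d}\frac{\phi(q^{\nu_i-\nu_j}t^{j-i})\,\phi(q^{\mu_i-\mu_{j+1}}t^{j-i})}{\phi(q^{\mu_i-\nu_j}t^{j-i})\,\phi(q^{\nu_i-\mu_{j+1}}t^{j-i})},\qquad\phi(x)=\prod_{k\ge0}\frac{1-txq^k}{1-xq^{k+1}} .$$
The integrand in (\ref{induct}) is bounded, so the expectation converges, to a limit depending only on the limiting gaps of $\mu$. \hfill$\Box$

\end{document}
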